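\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{esint}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}

\title[Poincar\'e inequalities on Loewner visual boundaries]{Loewner visual boundaries of dimension less than three support a $1$--Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

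\begin{abstract}
Heinonen asked when the Loewner boundary of a hyperbolic group supports a $1$--Poincar\'e inequality. For a visual metric of dimension $Q$, we prove that it always does if $Q<3$ or if the group is a Coxeter group. In general we give a necessary and sufficient condition, and we prove a $p$--Poincar\'e inequality for every $p\geq 1$ with $p>(Q-1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

A compact Ahlfors $Q$--regular metric space, with $Q>1$, is {\it Loewner} if it supports a $Q$--Poincar\'e inequality. Heinonen--Koskela \cite{HK} showed that much of the theory of quasiconformal maps extends to these spaces. They arise naturally in group theory: by Bonk--Kleiner \cite{BonkKleiner}, a metric on the boundary of a hyperbolic group that attains the Ahlfors regular conformal dimension $Q>1$ is Loewner.

A $p$--Poincar\'e inequality becomes stronger as $p$ decreases, and the case $p=1$ is an isoperimetric inequality. The classical Loewner boundaries, those of rank-one symmetric spaces \cite{Jerison} and of right-angled Fuchsian buildings \cite{BourdonPajot}, satisfy this strongest inequality. In both cases the metric is visual, and the proof uses an explicit description of the space. Heinonen asked under what assumptions a hyperbolic group with Loewner boundary has a $1$--Poincar\'e inequality on its boundary; the question is recorded in Kapovich's problem list \cite{Kapovich}. We prove the following for visual metrics.

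\begin{thm}\label{thm:intro_main}
Let $\Gamma$ be a hyperbolic group, and equip $\p\Gamma$ with a visual metric of Hausdorff dimension $Q>1$ and its Hausdorff measure. Suppose that $\p \Gamma$ is Loewner or, more generally, supports a $q$--Poincar\'e inequality for some $q<\infty$. Then:
\begin{enumerate}
\item $\p\Gamma$ supports a $p$--Poincar\'e inequality for every $p\geq 1$ with $p>(Q-1)/2$, and in particular a $1$--Poincar\'e inequality if $Q<3$,
\item $\p\Gamma$ supports a $1$--Poincar\'e inequality if and only if every set of zero perimeter is null or conull, and
\item if $\Gamma$ is a Coxeter group, then $\p\Gamma$ supports a $1$--Poincar\'e inequality.
\end{enumerate}
\end{thm}

A set has {\it zero perimeter} if its indicator function is an $L^1$--limit of Lipschitz functions with upper gradients that tend to $0$ in $L^1$; see Section~\ref{sec:flat}. The condition in the second part is thus qualitative and global, with no constants and no scales.

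Theorem~\ref{thm:intro_main} settles Heinonen's question for visual metrics when $Q<3$, and for visual metrics on boundaries of Coxeter groups in all dimensions: no further assumption is needed. It does not settle every form of the question. For other groups with $Q\geq 3$, we do not know whether the condition in the second part can fail. We also do not treat boundaries whose conformal dimension is attained only by non-visual metrics.

Keith--Zhong \cite{KeithZhong} proved that on a complete doubling space a $q$--Poincar\'e inequality with $q>1$ improves to the exponent $q-\varepsilon$, for some $\varepsilon>0$ depending on the space. To our knowledge, the resulting exponent $Q-\varepsilon$ was the best available for a general Loewner visual boundary. Schioppa \cite{Schioppa} showed that in general spaces one cannot reach the exponent $1$, even after passing to weak tangents. On fractals, Poincar\'e inequalities can be deduced from modulus estimates between balls when continua have positive capacity, as in Murugan--Shimizu \cite{MuruganShimizu}. In our setting that condition reads $p>Q-1$, and we use the group action to halve this threshold.

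\subsection{Connection to conformal dimension}

A Loewner metric attains the Ahlfors regular conformal dimension by Tyson \cite{Tyson}, and the converse holds for boundaries of hyperbolic groups by \cite{BonkKleiner}. Combining these results with Theorem~\ref{thm:intro_main} gives the following.

\begin{corollary}
Let $d$ be a visual metric of dimension $Q>1$ on the boundary of a hyperbolic group $\Gamma$. If $Q<3$ or $\Gamma$ is a Coxeter group, then the following are equivalent:
\begin{enumerate}
\item $Q$ is the Ahlfors regular conformal dimension of $\p\Gamma$,
\item $(\p\Gamma,d)$ supports a $q$--Poincar\'e inequality for some $q<\infty$,
\item $(\p\Gamma,d)$ supports a $1$--Poincar\'e inequality.
\end{enumerate}
\end{corollary}

Some hypothesis that ties the metric to the group is necessary.

\begin{example}[Loewner metrics that are not visual]\label{ex:building}
Let $Q$ be the conformal dimension of the boundary of a thick right-angled Fuchsian building as in \cite{BourdonPajot}; this includes cases with $Q<2$. For every $p<Q$ there is an Ahlfors $Q$--regular Loewner metric on this boundary which is quasisymmetric to the visual metrics and supports no $p$--Poincar\'e inequality. See Proposition~\ref{prop:example}.
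\end{example}

\subsection{Method of proof.}

We call a function {\it flat} if it is locally an $L^1$--limit of Lipschitz functions with upper gradients that tend to $0$ in $L^1$. If the $p$--Poincar\'e inequality fails, then we use the group to enlarge a sequence of bad balls. The limit is a non-constant flat function on a connected open subset of $\p\Gamma$ itself, and it can be chosen to have almost one derivative in $L^p$ (Proposition~\ref{prop:reduction}). The main step is to rule out such functions.

\begin{thm}[Theorem~\ref{thm:liouville}]
Under the hypotheses of Theorem~\ref{thm:intro_main}, let $\varphi$ be flat on a connected open subset of $\p\Gamma$. Suppose that the $p$-th power of the mean oscillation of $\varphi$ at scale $r$ has integral $O(r^\alpha)$ on compact sets, where $\alpha>(Q-1)/2$. Then $\varphi$ is constant.
\end{thm}

To prove this, we enlarge the boundary around a Lebesgue point and obtain a family of bi-Lipschitz curves that covers $\p\Gamma$ with density bounded above and below. Flat functions are constant along these curves and their translates. The translates carry any superlevel set of $\varphi$ into each ball of radius $t$, where it fills at least as much as a tube of length $t$ and width $t^2$. Together these tubes have dimension $(Q+1)/2$, which forces $\varphi$ to oscillate too much.

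Transferring curves from a weak tangent back to the boundary is an idea of Bonk--Kleiner \cite{BonkKleiner}, and blow-ups of measures on curves were studied by Cheeger--Kleiner--Schioppa \cite{CKS}. The absorption of an error term across scales is in the spirit of \cite{KeithZhong} and of Eriksson-Bique \cite{EB}. Reflections play a similar role to the one here in work of Barlow--Bass \cite{BarlowBass} and Bourdon--Kleiner \cite{BourdonKleiner}.

\section{Preliminaries}

\subsection{Visual metrics}

Let $\Gamma$ be a non-elementary hyperbolic group acting geometrically on a proper geodesic space $Y$ with basepoint $o$. A metric $d$ on $X=\p Y=\p\Gamma$ is {\it visual} if, for some $\epsilon>0$, the distance $d(x,y)$ is within a bounded factor of $e^{-\epsilon (x|y)_o}$. By Coornaert \cite{Coornaert}, the Hausdorff measure $\mu$ in the dimension $Q$ of $X$ is {\it Ahlfors regular}: $\mu(B(x,r))$ is within a bounded factor of $r^Q$ for $r \leq \diam X$. Every $\Gamma$--orbit in $X$ is dense.

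\begin{notation}
We normalize so that $\diam X=1$ and $\mu(X)=1$. Balls are open. We write $a\lesssim b$ if $a\leq Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Unless we say otherwise, $C$ depends only on $X$ and the action. The mean of $f$ over $B$ is $f_B=\fint_B f\,d\mu$.
\end{notation}

The next lemma is a standard form of Sullivan's conformal elevator.

\begin{lemma}[Expanding elements]\label{lem:expand}
Every element of $\Gamma$ is bi-Lipschitz on $X$. For $z\in X$ and $0<t\leq 1$ there is $g=g_{z,t}\in\Gamma$ with
\begin{equation}\label{eq:expand}
d(gx,gy)\asymp \frac{t\,d(x,y)}{(t+d(x,z))(t+d(y,z))} \qquad\text{for all } x,y\in X.
\end{equation}
In particular, there are $c_0, C_0>0$ so that the following hold for $\Lambda\geq 1$ and $\varepsilon, \rho\in(0,1]$.
\begin{enumerate}[(a)]
\item The map $g$ is $(C_0/t)$--Lipschitz. On $B(z,\Lambda t)$ we have $d(gx,gy)\asymp d(x,y)/t$, with constants depending on $\Lambda$.
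\item If $x\in B(z,t)$, then $gB(x,\varepsilon t)\supseteq B(gx,c_0\varepsilon)$.
\item The set $g(X\setminus B(z,\Lambda t))$ has diameter at most $C_0/\Lambda$.
\item On $X\setminus B(z,\rho)$ we have $d(gx,gy)\asymp t\,d(x,y)$, with constants depending on $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
A change of basepoint changes Gromov products by a bounded amount, which gives the first claim. Let $v$ be the point at distance $T=-\epsilon^{-1}\log t$ from $o$ on a ray to $z$, and choose $g$ so that $g^{-1}o$ is uniformly close to $v$. Up to bounded errors,
\[ (gx|gy)_o=(x|y)_v=(x|y)_o+T-(x|v)_o-(y|v)_o \quad\text{and}\quad (x|v)_o=\min\{(x|z)_o,T\}. \]
Exponentiating gives \eqref{eq:expand}. Items (a)--(d) follow from \eqref{eq:expand} and the triangle inequality.
\end{proof}

Since $\mu$ is a Hausdorff measure, each of these bounds on distances gives a bound on measures. We use this without further comment.

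\subsection{Poincar\'e inequalities}

For background, see \cite{HKST}. A Borel function $h:X\to[0,\infty]$ is an {\it upper gradient} of $f$ if $|f(x)-f(y)|\leq\int_\gamma h\,ds$ whenever $\gamma$ is a rectifiable curve from $x$ to $y$. We measure mean oscillation by
\[ \omega_f(x,r)=\fint_{B(x,r)}\fint_{B(x,r)}|f(y)-f(y')|\,d\mu(y)\,d\mu(y'). \]
If $B(x,r)\subseteq B(y,s)$, then, with constants depending on an upper bound for $s/r$,
\begin{equation}\label{eq:nested}
\omega_f(x,r)\lesssim\omega_f(y,s) \quad\text{and}\quad |f_{B(x,r)}-f_{B(y,s)}|\lesssim \omega_f(y,s).
\end{equation}
Consequently, for fixed $p \geq 1$,
\begin{equation}\label{eq:average}
\omega_f(x,r)^p\lesssim\fint_{B(x,r)}\omega_f(y,2r)^p\,d\mu(y).
\end{equation}

\begin{defn}[Poincar\'e inequality]
Let $1\leq p<\infty$. The space $X$ supports a {\it $p$--Poincar\'e inequality} if there is $C\geq 1$ so that
\[ \omega_f(x,r)^p\leq Cr^p\fint_{B(x,Cr)}h^p\,d\mu \]
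for every ball $B(x,r)$, every Lipschitz function $f$, and every upper gradient $h$ of $f$.
\end{defn}

On a complete doubling space, allowing all integrable $f$ gives the same notion, and a Poincar\'e inequality implies {\it quasiconvexity}: any two points are joined by a curve of length comparable to their distance \cite[Chapter 8]{HKST}.

The {\it $q$--modulus} of a curve family is the infimum of $\int h^q\,d\mu$ over Borel functions $h\geq 0$ with $\int_\gamma h\,ds\geq1$ for every curve in the family. A $q$--Poincar\'e inequality implies that the non-constant rectifiable curves have positive $q$--modulus, since otherwise every function has upper gradients of arbitrarily small $L^q$--norm.

For the rest of the paper, $X$ satisfies the hypotheses of Theorem~\ref{thm:intro_main}.

\subsection{Flat functions}\label{sec:flat}

\begin{defn}[Flat and regular functions]
Let $\Omega\subseteq X$ be open, and let $\varphi\in L^1_{loc}(\Omega)$. The function $\varphi$ is {\it flat} if for every compact $K\subseteq\Omega$ there are Lipschitz functions $f_n:X\to\R$ with upper gradients $h_n$ so that
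\[ \int_K\bigl(|f_n-\varphi|+h_n\bigr)\,d\mu\to 0. \]
A Borel set $A$ has {\it zero perimeter} if $\one_A$ is flat on $X$; compare \cite{Miranda}. For $p\geq 1$ and $\alpha>0$, the function $\varphi$ is {\it $(p,\alpha)$--regular} if for every compact $K\subseteq\Omega$,
\[ \int_K\omega_\varphi(x,r)^p\,d\mu(x)=O(r^\alpha)\quad\text{as } r\to0. \]
\end{defn}

Elements $g$ of $\Gamma$ are bi-Lipschitz, so both properties pass from $\varphi$ to the function $\varphi\circ g^{-1}$ on $g\Omega$. We call a function {\it constant} if it is constant almost everywhere.

\begin{lemma}[Operations on flat functions]\label{lem:flat}
\leavevmode
\begin{enumerate}[(a)]
\item A weak-$*$ limit in $L^\infty(\Omega)$ of a sequence of flat functions is flat.
\item If $\varphi$ is flat, then so is $\one_{\{\varphi>a\}}$ for every $a\in\R$.
\item A bounded function that is flat on $X\setminus\{w\}$ is flat on $X$.
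\end{enumerate}
\end{lemma}
\begin{proof}
Flat functions form a vector space that is closed under $L^1_{loc}$--convergence and under post-composition with Lipschitz functions. Item (a) follows by Mazur's lemma. Item (b) follows by taking the limit of $\min\{1,n(\varphi-a)_+\}$.

For (c), suppose $|\varphi|\leq 1$, and take $f_n$ and $h_n$ for $K=X\setminus B(w,s)$. By truncation we may assume $|f_n|\leq 1$. Let $\chi:X\to[0,1]$ be a $(1/s)$--Lipschitz function equal to $0$ on $B(w,2s)$ and to $1$ outside $B(w,3s)$. Then $h_n\one_K+s^{-1}\one_{B(w,4s)}$ is an upper gradient of $\chi f_n$. For large $n$ its integral is $O(s^{Q-1})$, and $\|\chi f_n-\varphi\|_1=O(s^Q)$. Since $Q>1$, we conclude by letting $s\to0$.
\end{proof}

\section{Curves in the boundary}

The {\it occupation measure} of a finite Borel measure $\pi$ on the space of curves $[0,1]\to X$ is
\[ \overline\pi(A)=\int\int_0^1\one_A(\gamma(s))\,ds\,d\pi(\gamma). \]
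We call the inner integral the {\it time} that $\gamma$ spends in $A$.

\begin{prop}[Curves that cover the boundary evenly]\label{prop:curves}
There are $L\geq1$ and a finite Borel measure $\Pi$ on the $L$--bi-Lipschitz curves $[0,1]\to X$ so that $\overline\Pi\asymp\mu$.
\end{prop}
\begin{proof}
We first find a measure on curves whose occupation measure is absolutely continuous; this is a case of the duality studied in \cite{ADS}. By countable subadditivity of modulus, there are $\ell,\delta>0$ so that the curves of length at most $\ell$ with endpoints at least $\delta$ apart have $q$--modulus $M>0$. Let $\cK$ be the compact space of $\ell$--Lipschitz curves $[0,1]\to X$ with endpoints at least $\delta$ apart. Using constant speed parametrizations, every continuous $h\geq 0$ satisfies
\[ \min_{\gamma\in\cK}\int_0^1h(\gamma(s))\,ds\leq \delta^{-1}M^{-1/q}\|h\|_q. \]
Apply the minimax theorem \cite{Sion} to the pairing $\int h\,d\overline\pi$ between probability measures $\pi$ on $\cK$ and continuous $h\geq0$ with $\|h\|_q\leq1$. We obtain a single $\pi$ so that $\int h\,d\overline\pi\lesssim\|h\|_q$ for all continuous $h\geq 0$. Thus $\overline\pi=u\mu$ for some $u\in L^1(\mu)$.

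Next we select pieces of curves that are nearly straight. Let $P$ be the product of $\pi$ and Lebesgue measure on $\cK\times[0,1]$. Each $\gamma\in\cK$ has speed at least $\delta$ on a set of times of positive measure. By Kirchheim's metric differentiation theorem \cite{Kirchheim}, at almost every such time $s$,
\begin{equation}\label{eq:straight}
d\bigl(\gamma(s+ta),\gamma(s+tb)\bigr)\geq t\bigl(\delta|a-b|-\varepsilon_t\bigr)
\end{equation}
for all $a,b\in[-1,1]$, where $\varepsilon_t\to0$ as $t\to0$. Restrict $t$ to the sequence $1/n$. By Egorov's theorem, there is a Borel set $D\subseteq\cK\times[0,1]$ with $P(D)>0$ on which $s$ is bounded away from $0$ and $1$, and on which $\varepsilon_t$ may be taken independent of $(\gamma,s)$. The image of $P|_D$ under $(\gamma,s)\mapsto\gamma(s)$ is $u'\mu$, where $0\leq u'\leq u$ and $u'\neq 0$. Fix a Lebesgue point $z$ of both functions with $0<u'(z)\leq u(z)<\infty$.

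Let $D_t$ be the set of $(\gamma,s)\in \cK\times[0,1-t]$ so that $\gamma([s,s+t])\subseteq B(z,(\ell+1)t)$ and \eqref{eq:straight} holds for all $a,b\in[0,1]$. Let $\pi_t$ be the image of $P|_{D_t}$ under the map that sends $(\gamma,s)$ to the curve $a\mapsto\gamma(s+ta)$. For small $t$, if $(\gamma,s)\in D$ and $\gamma(s)\in B(z,t)$, then $(\gamma,s-ta)\in D_t$ for every $a\in[0,1]$. Translation invariance of Lebesgue measure therefore gives
\begin{equation}\label{eq:sandwich}
u'\mu|_{B(z,t)}\ \leq\ \overline{\pi_t}\ \leq\ u\mu|_{B(z,(\ell+1)t)}.
\end{equation}

Let $\Pi_t$ be the image of $t^{-Q}\pi_t$ under $g_{z,t}$. These measures have bounded mass, and by Lemma~\ref{lem:expand}(a) they are concentrated on uniformly Lipschitz curves. Pass to a subsequence so that $\Pi_t$ converges weakly to a measure $\Pi'$ and $g_{z,t}z$ converges to a point $z'$. By \eqref{eq:straight}, the curves in the support of $\Pi'$ are uniformly bi-Lipschitz. Replacing $u$ and $u'$ in \eqref{eq:sandwich} by the constants $u(z)$ and $u'(z)$ changes the two outer measures by $o(t^Q)$ in total variation. Since the occupation measure depends weakly continuously on the measure on curves, Lemma~\ref{lem:expand}(a,b) yields
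\[ \mu|_{B(z',c_0/2)}\lesssim\overline{\Pi'}\lesssim\mu. \]
Finitely many $\Gamma$--translates of $B(z',c_0/2)$ cover $X$. Let $\Pi$ be the sum of the corresponding translates of~$\Pi'$.
\end{proof}

Fix $\Pi$ and $L$ as in Proposition~\ref{prop:curves}.

\begin{lemma}[Flat functions along curves]\label{lem:along}
If $\varphi$ is flat on $\Omega$, then $\varphi\circ\gamma$ is constant almost everywhere on $[0,1]$ for $\Pi$--almost every curve $\gamma$ contained in $\Omega$.
\end{lemma}
\begin{proof}
Let $K\subseteq\Omega$ be compact, and take $f_n$ and $h_n$ as in the definition of flatness. Since $\overline\Pi\lesssim\mu$,
\[ \int_{\{\gamma\subseteq K\}}\int_0^1\!\!\int_0^1|\varphi(\gamma(s))-\varphi(\gamma(s'))|\,ds\,ds'\,d\Pi(\gamma)\lesssim\int_K\bigl(|\varphi-f_n|+h_n\bigr)\,d\mu\to0. \]
Now exhaust $\Omega$ by compact sets.
\end{proof}

The next proposition constructs the tubes described in the introduction. Its constants do not depend on the flat function.

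\begin{prop}[Superlevel sets enter every ball]\label{prop:tubes}
For every $m\in(0,1]$ there are $\rho>0$, $\delta\in(0,\rho/4)$ and $\Lambda,C\geq1$ so that balls of radius $\rho$ have measure at most $m/2$ and the following holds. Let $\varphi$ be flat on an open set $\Omega\supseteq X\setminus B(w,\delta)$, and suppose $\mu(\{\varphi\geq1\})\geq m$. Then for every $z\notin B(w,\rho)$ and $0<t\leq1$ there is a probability measure $\nu_{z,t}\ll\mu$, concentrated on $\{\varphi\geq1\}\cap B(z,\Lambda t)$, with
\[ \nu_{z,t}(B(x,r))\leq C\,t^{-Q}\,r^{(Q+1)/2}\qquad\text{for all } x\in X \text{ and } r>0. \]
\end{prop}
\begin{proof}
We use two facts about a set $S$ of diameter at most $s\leq1$. First, an $L$--bi-Lipschitz curve spends time at most $Ls$ in $S$. Second, if such a curve meets $S$, then it spends time at least $s/(2L)$ in a fixed ball of radius $3s$. Since $\overline\Pi\lesssim\mu$, the curves that meet $S$ have $\Pi$--measure $\lesssim s^{Q-1}$.

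Choose $\rho$ so that balls of radius $\rho$ have measure at most $m/2$. Implicit constants may now depend on $m$, but not on $\delta$. Let $g=g_{z,t}$ and $E=\{\varphi\geq1\}\setminus B(z,\rho)$, so that $\mu(E)\geq m/2$. Both $E$ and $B(w,\delta)$ lie outside $B(z,\rho/2)$. By Lemma~\ref{lem:expand}(d),
\[ \mu(gE)\gtrsim t^Q,\qquad \diam gE\lesssim t,\qquad \diam gB(w,\delta)\lesssim\delta t. \]
By the first fact and the bound $\overline\Pi\gtrsim\mu$, the curves that spend positive time in $gE$ have $\Pi$--measure $\gtrsim t^{Q-1}$. By the second, the curves that meet $gB(w,\delta)$ have $\Pi$--measure $\lesssim(\delta t)^{Q-1}$. Let $F$ be the set of curves that spend positive time in $gE$ and are contained in $g\Omega$. Since $Q>1$, we may fix $\delta$, depending only on $m$, so that
\[ \Pi(F)\gtrsim t^{Q-1}. \]
By Lemma~\ref{lem:along} applied to $\varphi\circ g^{-1}$, almost every curve in $F$ spends almost all of its time in $g\{\varphi\geq1\}$.

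Let $\sigma$ be the occupation measure of $\Pi|_F/\Pi(F)$. It is an absolutely continuous probability measure concentrated on $g\{\varphi\geq1\}$, and every Borel set $S$ satisfies
\[ \sigma(S)\lesssim\min\bigl\{\diam S,\ t^{1-Q}(\diam S)^Q\bigr\}\leq t^{(1-Q)/2}(\diam S)^{(Q+1)/2}. \]
By Lemma~\ref{lem:expand}(c), there is $\Lambda$ so that $g(X\setminus B(z,\Lambda t))$ has diameter at most $1/(2L)$. The first fact then gives $\sigma(gB(z,\Lambda t))\geq1/2$. Let $\nu_{z,t}$ be the normalized restriction of $(g^{-1})_*\sigma$ to $B(z,\Lambda t)$. Since $\diam gB(x,r)\lesssim r/t$,
\[ \nu_{z,t}(B(x,r))\lesssim t^{(1-Q)/2}(r/t)^{(Q+1)/2}=t^{-Q}r^{(Q+1)/2}.\qedhere \]
\end{proof}

\begin{corollary}\label{cor:vanish}
A flat function on $X$ that vanishes on a non-empty open set is zero.
\end{corollary}
\begin{proof}
Otherwise, some multiple $\varphi$ of the function has $m=\mu(\{\varphi\geq1\})>0$. Choose $z$ in the open set and $w\notin B(z,\rho)$. Proposition~\ref{prop:tubes} gives a contradiction for small $t$.
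\end{proof}

\section{Rigidity of flat functions}

Fix $\theta\in(0,1/2)$ so that $\mu(B(x,r))\geq2\theta\,\mu(B(y,2r))$ for all $x,y\in X$ and $r>0$. A ball is {\it balanced} for a set $A$ if $A$ and $X\setminus A$ each occupy at least the fraction $\theta$ of its measure.

\begin{lemma}[Balanced balls]\label{lem:balanced}
Let $\Omega$ be a connected open set, and suppose that $A\subseteq\Omega$ and $\Omega\setminus A$ have positive measure. There is a compact set $K\subseteq\Omega$ so that for every sufficiently small $t$, some ball $B(z,t)$ with $z\in K$ is balanced for $A$.
\end{lemma}
\begin{proof}
Since $X$ is quasiconvex, there is a path $K$ in $\Omega$ from a density point of $A$ to a density point of $\Omega\setminus A$. Consider the points $z\in K$ for which $A$ occupies at least half of $B(z,t/2)$, and those for which $X\setminus A$ does. These two sets cover $K$, and both are non-empty for small $t$. As $K$ is connected, they contain points $z$ and $z'$ with $d(z,z')<t/2$. Then $B(z,t)$ is balanced.
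\end{proof}

\begin{thm}\label{thm:liouville}
Let $p\geq1$ and $\alpha>(Q-1)/2$. A flat $(p,\alpha)$--regular function on a connected open set $\Omega\subseteq X$ is constant.
\end{thm}
\begin{proof}
Suppose $\varphi$ is a non-constant such function. We first move it into the position required by Proposition~\ref{prop:tubes}. Choose $a$ so that $A=\{\varphi>a\}$ and $\Omega\setminus A$ have positive measure. Take a small balanced ball $B(z,t)$ from Lemma~\ref{lem:balanced}, and let $g=g_{z,t}$. By Lemma~\ref{lem:expand}(a), both $gA$ and $g(\Omega\setminus A)$ have measure at least $2m$, where $m>0$ is independent of $t$. Let $\rho,\delta,\Lambda$ be given by Proposition~\ref{prop:tubes} for this $m$. By Lemma~\ref{lem:expand}(c), if $t$ is small enough, then $X\setminus g\Omega$ lies in a ball $B(w,\delta)$. There is $b>a$ so that $g\{\varphi\geq b\}$ has measure at least $m$. After replacing $\varphi$ by $(\varphi\circ g^{-1}-a)/(b-a)$, we may therefore assume
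\[ \Omega\supseteq X\setminus B(w,\delta),\qquad\mu(\{\varphi\geq1\})\geq m,\qquad\mu(\{\varphi\leq0\})\geq2m. \]
From now on, implicit constants may depend on $\varphi$, $p$ and $\alpha$, and $t$ denotes a new small parameter.

By the Lebesgue differentiation theorem, for small $t$ the set of $z\notin B(w,\rho)$ with $\varphi_{B(z,t)}\leq1/2$ has measure at least $m$. A maximal $t$--separated subset $\{z_1,\dots,z_N\}$ of this set has $N\gtrsim t^{-Q}$. Let $\nu=\frac1N\sum_i\nu_{z_i,t}$. A ball of radius $r\leq(\Lambda+1)t$ meets boundedly many of the balls $B(z_i,\Lambda t)$. Hence
\[ \nu(B(y,r))\lesssim r^{(Q+1)/2}\qquad\text{for } y\in X \text{ and } r\leq(\Lambda+1)t. \]
For small $t$, the $(\Lambda+1)t$--neighborhood of the support of $\nu$ lies in the compact subset $K=X\setminus B(w,\rho/2)$ of $\Omega$. Put $\beta=\alpha-(Q-1)/2>0$. By \eqref{eq:average}, Fubini's theorem and regularity, for $r\leq(\Lambda+1)t$,
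\begin{equation}\label{eq:trace}
\int\omega_\varphi(x,r)^p\,d\nu(x)\lesssim r^{-Q}\int_K\omega_\varphi(y,2r)^p\,\nu(B(y,r))\,d\mu(y)\lesssim r^{\beta}.
\end{equation}

Since $\nu\ll\mu$, almost every point $x$ with respect to $\nu$ is a Lebesgue point of $\varphi$, satisfies $\varphi(x)\geq1$, and lies in some $B(z_i,\Lambda t)$. Let $r_j=2^{-j}(\Lambda+1)t$. Then $B(z_i,t)\subseteq B(x,r_0)$, and \eqref{eq:nested} gives
\[ \frac12\leq\varphi(x)-\varphi_{B(z_i,t)}\lesssim\sum_{j\geq0}\omega_\varphi(x,r_j). \]
Integrate against the probability measure $\nu$, and apply H\"older's inequality and \eqref{eq:trace}. We obtain $1\lesssim\sum_{j}r_j^{\beta/p}\lesssim t^{\beta/p}$, which is false for small $t$.
\end{proof}

A smaller amount of regularity is enough to turn a flat function on an open set into a flat function on all of $X$.

\begin{prop}[From local to global]\label{prop:global}
Suppose that every set of zero perimeter in $X$ is null or conull, and let $\alpha>0$. Then a flat $(1,\alpha)$--regular function on a connected open set $\Omega\subseteq X$ is constant.
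\end{prop}
\begin{proof}
Suppose $\varphi$ is a non-constant such function. We have $\int_\R\omega_{\one_{\{\varphi>a\}}}(x,r)\,da=\omega_\varphi(x,r)$. Multiply by $r^{-\alpha/2}$, integrate over a compact subset of $\Omega$, and sum over small dyadic $r$. The result is finite, so $\one_{\{\varphi>a\}}$ is $(1,\alpha/2)$--regular for almost every $a$. Fix such an $a$ for which $A=\{\varphi>a\}$ and $\Omega\setminus A$ have positive measure. The function $\one_A$ is flat on $\Omega$ by Lemma~\ref{lem:flat}(b). Let $K'\subseteq\Omega$ be a compact neighborhood of the set $K$ from Lemma~\ref{lem:balanced}.

Fix $\varepsilon\in(0,1/2)$. We claim that there is $t_0>0$ so that if $z\in K'$, $r\leq t_0$, and $B(z,r)$ is balanced, then
\begin{equation}\label{eq:mixed}
\mu(B'\cap A)\gtrsim\mu(B')\quad\text{and}\quad\mu(B'\setminus A)\gtrsim\mu(B')
\end{equation}
for every ball $B'=B(x,\varepsilon r/2)$ with $x\in B(z,r/2)$. Here $t_0$ depends on $\varepsilon$, but the implicit constants do not.

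To prove the claim, consider any sequence of such data $z_n,r_n,x_n,B_n'$ with $r_n\to0$, and let $g_n=g_{z_n,r_n}$. The sets $X\setminus g_n\Omega$ have diameters tending to zero. After passing to a subsequence, they are eventually contained in each neighborhood of some point, the points $g_nx_n$ converge to a point $y$, and the functions $\one_{g_nA}$ have a weak-$*$ limit. By Lemma~\ref{lem:flat}(a,c), this limit is flat on $X$. By Lemma~\ref{lem:flat}(b) and the hypothesis, it is a constant $\kappa$. Since $B(z_n,r_n)$ is balanced, $\kappa\gtrsim1$ and $1-\kappa\gtrsim1$. For large $n$, the set $g_nB'_n$ contains $B(y,c_0\varepsilon/4)$ by Lemma~\ref{lem:expand}(b), so it meets both $g_nA$ and its complement in measure $\gtrsim\varepsilon^Q$. As $g_n$ is $(C_0/r_n)$--Lipschitz, \eqref{eq:mixed} holds for $B_n'$. Thus there is no sequence of counterexamples with $r_n\to 0$, and the claim follows.

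Choose a balanced ball $B(z_0,t)$ with $t\leq t_0$ and $B(z_0,10t)\subseteq K'$. Let $U_k$ be the union of the balanced balls $B(z,r)$ with $r\leq\varepsilon^kt$ and $d(z,z_0)\leq(2-2^{1-k})t$. We estimate $\mu(U_k)$ in two ways.

Let $B(z,r)$ be one of the balls defining $U_k$, and let $B'$ be as in \eqref{eq:mixed}. One of $A$ and $X\setminus A$ occupies at least half of $B'$; call the other $A'$. Let $x'\in B'$ be a density point of $A'$. The set $X\setminus A'$ occupies at least the fraction $\theta$ of $B(x',s)$ for $s=\varepsilon r$. Let $s$ be the smallest of the radii $2^{-j}\varepsilon r$, $j\geq 0$, with this property. Then $A'$ occupies more than half of $B(x',s/2)$, so $B(x',s)$ is balanced and $x'\in U_{k+1}$. By \eqref{eq:mixed}, $\mu(U_{k+1}\cap B')\gtrsim\mu(B')$. Summing over a maximal disjoint family of the balls $B'$ gives $\mu(U_{k+1}\cap B(z,r))\gtrsim\mu(B(z,r))$. The $5r$--covering lemma now yields $\mu(U_{k+1})\geq c\,\mu(U_k)$, where $c>0$ is independent of $\varepsilon$. Hence $\mu(U_k)\geq c^k\mu(U_0)>0$.

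On the other hand, if $B(z,r)$ is balanced and $2^{-j-1}<r\leq2^{-j}$, then $\omega_{\one_A}(y,2^{1-j})\gtrsim1$ for all $y\in B(z,r)$. Therefore
\[ \mu(U_k)\lesssim\sum_{j\,:\,2^{-j}<2\varepsilon^kt}\ \int_{K'}\omega_{\one_A}(y,2^{1-j})\,d\mu(y)=O(\varepsilon^{k\alpha/2})\quad\text{as } k\to\infty. \]
The two estimates are incompatible if $\varepsilon^{\alpha/2}<c$.
\end{proof}

\begin{prop}[Coxeter groups]\label{prop:coxeter}
If $\Gamma$ is a Coxeter group, then every set of zero perimeter in $X$ is null or conull.
\end{prop}
\begin{proof}
Let $s$ be a Coxeter generator. The group is the disjoint union of $W=\{v\in\Gamma : |sv|>|v|\}$ and $sW$, and every edge of the Cayley graph from $W$ to $sW$ has the form $\{v,sv\}$ \cite[Chapters 3--4]{Davis}. Let $H\subseteq X$ be the limit set of $W$, so that $H$ is closed and $X=H\cup sH$. If sequences in $W$ and $sW$ converge to the same point $x \in X$, then the geodesics between them contain edges $\{v_n,sv_n\}$ that converge to $x$. Thus $s$ fixes $H\cap sH$ pointwise.

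Suppose $\varphi=\one_A$ is flat on $X$, with approximating functions $f_n$. We show that $\varphi=\varphi\circ s$. If $H=X$, then $s$ acts trivially, so assume $H\neq X$. The Lipschitz functions $f_n-f_n\circ s$ vanish on $H\cap sH$ and have upper gradients that tend to $0$ in $L^1$. Every curve from $H$ to $X\setminus H$ meets $H\cap sH$. Hence $(f_n-f_n\circ s)\one_H$ has the same upper gradient, and it is Lipschitz by quasiconvexity. So $(\varphi-\varphi\circ s)\one_H$ is flat on $X$. It vanishes on the open set $X\setminus H$, so it is zero by Corollary~\ref{cor:vanish}. Thus $\varphi=\varphi\circ s$ almost everywhere on $H$, and therefore also on $sH$.

It follows that $A$ is $\Gamma$--invariant up to null sets. If $A$ has a density point $z$, then for every $\Lambda\geq 1$, Lemma~\ref{lem:expand}(a,c) gives
\[ \mu(X\setminus A)=\lim_{t\to0}\mu\bigl(g_{z,t}(X\setminus A)\bigr)\lesssim\Lambda^{-Q}. \]
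Hence $A$ is conull.
\end{proof}

\section{Improvement of the Poincar\'e inequality}

\begin{prop}[Reduction to flat functions]\label{prop:reduction}
Let $p\geq1$ and $0<\alpha<p$. If every flat $(p,\alpha)$--regular function on a connected open subset of $X$ is constant, then $X$ supports a $p$--Poincar\'e inequality.
\end{prop}
\begin{proof}
By quasiconvexity, there is $\lambda\geq1$ so that for every $y\in X$ the ball $B(y,3C_0/\lambda)$ lies in a single component of $B(y,c_0/2)$. We first prove a Poincar\'e inequality with an error term: for every $\eta>0$ there is $C_\eta$ so that
\begin{equation}\label{eq:error}
\omega_f(x,r)^p\leq\eta\sum_{j\geq1}2^{j\alpha}\fint_{B(x,\lambda r)}\omega_f(x',2^{-j}r)^p\,d\mu(x')+C_\eta\,r^p\fint_{B(x,\lambda r)}h^p\,d\mu
\end{equation}
for all $x\in X$, all $r\leq1/\lambda$, and every Lipschitz function $f$ with upper gradient $h$.

If this fails for some $\eta$, then there are $x_n,r_n,f_n,h_n$ with $\omega_{f_n}(x_n,r_n)=1$ so that the sum in \eqref{eq:error} is at most $1/\eta$ and $r_n^p\fint_{B(x_n,\lambda r_n)}h_n^p\,d\mu\to0$. Let $g_n=g_{x_n,\lambda r_n}$ and $\varphi_n=f_n\circ g_n^{-1}$. We may assume that $g_nx_n$ converges to a point $y$. Let $\Omega$ be the component of $B(y,c_0/2)$ that contains $y$; it is open.

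For large $n$, the ball $B(y,3c_0/4)$ lies in $g_nB(x_n,\lambda r_n)$, and on this ball $g_n^{-1}$ multiplies distances by a factor $\asymp r_n$. This has two consequences. First, the Lipschitz function $\varphi_n$ has an upper gradient that is $\lesssim r_n\,h_n\circ g_n^{-1}$ on $\Omega$, and whose integral over $\Omega$ therefore tends to zero. Second, there is $s_0>0$, independent of $n$, with the following property. For $s\leq s_0$ there is $j\geq1$ with $2^{-j}\asymp s$ so that $g_n^{-1}B(y',s)\subseteq B(g_n^{-1}y',2^{-j}r_n)$ for all $y'\in\Omega$. These two sets have comparable measure, so
\begin{equation}\label{eq:uniform}
\int_\Omega\omega_{\varphi_n}(y',s)^p\,d\mu(y')\lesssim\fint_{B(x_n,\lambda r_n)}\omega_{f_n}(x',2^{-j}r_n)^p\,d\mu(x')\lesssim s^\alpha/\eta.
\end{equation}

By \eqref{eq:average} and \eqref{eq:uniform}, the mean oscillation of $\varphi_n$ on any fixed small ball in $\Omega$ is bounded in $n$. Since $\Omega$ is connected, chains of such balls show that the $\varphi_n$ are bounded in $L^1_{loc}(\Omega)$ after subtracting constants. Cover a compact subset of $\Omega$ by the balls of radius $s$ centered on a maximal $s$--separated subset. By \eqref{eq:average} and \eqref{eq:uniform} again, on this compact set $\varphi_n$ is within $O(s^{\alpha/p})$ in $L^1$ of a step function whose values are the means of $\varphi_n$ on these balls. For fixed $s$, these step functions form a bounded subset of a finite-dimensional space. Hence a subsequence of the $\varphi_n$ converges in $L^1_{loc}(\Omega)$ to a function $\varphi$.

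The function $\varphi$ is flat, and it is $(p,\alpha)$--regular by \eqref{eq:uniform} and Fatou's lemma. So $\varphi$ is constant. However, for large $n$ the set $g_nB(x_n,r_n)$ lies in the ball $B(y,2C_0/\lambda)$, which is relatively compact in $\Omega$. Therefore $\omega_{\varphi_n}(y,2C_0/\lambda)\gtrsim\omega_{f_n}(x_n,r_n)=1$. This contradiction proves \eqref{eq:error}.

It remains to absorb the error term. Fix $f$, $h$, $x_0 \in X$ and $r\leq1/\lambda$. For $k\geq0$ let
\[ s_k=2^{-k}r,\qquad B_k=B\bigl(x_0,\ r+2\lambda(r-s_k)\bigr),\qquad a_k=s_k^{-p}\int_{B_k}\omega_f(x,s_k)^p\,d\mu(x). \]
Since $f$ is Lipschitz, $M=\sup_ka_k$ is finite. Let $B_\infty=B(x_0,(1+2\lambda)r)$. If $x\in B_k$, then $B(x,\lambda s_k)\subseteq B_{k+1}$. Integrating \eqref{eq:error} at radius $s_k$ over $B_k$ and using Fubini's theorem gives
\[ a_k\leq C_1\eta\sum_{j\geq1}2^{j(\alpha-p)}a_{k+j}+C_1C_\eta\int_{B_\infty}h^p\,d\mu, \]
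where $C_1$ depends only on the Ahlfors regularity of $\mu$. As $\alpha<p$, we may fix $\eta$ so that the first term on the right is at most $M/2$. Then $M\leq 2C_1C_\eta\int_{B_\infty}h^p\,d\mu$, and \eqref{eq:average} yields
\[ \omega_f(x_0,r/2)^p\lesssim r^{p-Q}a_0\lesssim r^p\fint_{B_\infty}h^p\,d\mu. \]
This is the $p$--Poincar\'e inequality for balls of radius at most $1/(2\lambda)$. The connected space $X$ is covered by finitely many balls of that radius, and chaining them gives the inequality for larger balls.
\end{proof}

We can now assemble the proof of Theorem~\ref{thm:intro_main}, which we restate.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a hyperbolic group, and equip $\p\Gamma$ with a visual metric of Hausdorff dimension $Q>1$ and its Hausdorff measure. Suppose that $\p\Gamma$ supports a $q$--Poincar\'e inequality for some $q<\infty$. Then:
\begin{enumerate}
\item\label{item:1} $\p\Gamma$ supports a $p$--Poincar\'e inequality for every $p\geq 1$ with $p>(Q-1)/2$,
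\item\label{item:2} $\p\Gamma$ supports a $1$--Poincar\'e inequality if and only if every set of zero perimeter is null or conull, and
\item\label{item:3} if $\Gamma$ is a Coxeter group, then $\p\Gamma$ supports a $1$--Poincar\'e inequality.
\end{enumerate}
\end{thm}
\begin{proof}
For Item~(\ref{item:1}), choose $\alpha$ with $(Q-1)/2<\alpha<p$, and apply Theorem~\ref{thm:liouville} and Proposition~\ref{prop:reduction}.

Suppose the $1$--Poincar\'e inequality holds and $A$ has zero perimeter. Applying the inequality on all of $X$ to the functions that approximate $\one_A$ shows that $\one_A$ is constant. The converse follows from Propositions~\ref{prop:global} and~\ref{prop:reduction} with $p=1$ and $\alpha=1/2$. This proves Item~(\ref{item:2}), and Item~(\ref{item:3}) then follows from Proposition~\ref{prop:coxeter}.
\end{proof}

Finally, we justify Example~\ref{ex:building}. A set $S$ is {\it uniformly disconnected} if there is $c>0$ so that no two distinct points $x,y\in S$ are joined by a finite chain in $S$ with steps at most $c\,d(x,y)$. The boundary of a thick right-angled Fuchsian building has a Loewner visual metric \cite{BourdonPajot}. A wall of the building is a convex tree that separates it into convex half-spaces, so the limit set of a wall is uniformly disconnected and disconnects the boundary. The next proposition therefore applies. The deformation it uses is a standard one, going back to the strong $A_\infty$ weights of David--Semmes \cite{DavidSemmes}.

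\begin{prop}[Deforming the metric]\label{prop:example}
Suppose that $(X,d)$ is Loewner and that a closed uniformly disconnected set $S$ disconnects $X$. For every $p\in[1,Q)$ there is an Ahlfors $Q$--regular Loewner metric on $X$ that is quasisymmetric to $d$ and supports no $p$--Poincar\'e inequality.
\end{prop}
\begin{proof}
Let $\tau(x)=d(x,S)$, and choose $\kappa>0$ with $\kappa Q>p(1+\kappa)$. Define $d'(x,y)$ to be the infimum of $\int_\gamma\tau^\kappa\,ds$ over rectifiable curves from $x$ to $y$. Since $S$ is uniformly disconnected, a curve of diameter at least $r$ contains a point at which $\tau\gtrsim r$, and hence a subcurve of diameter $\gtrsim r$ on which $\tau\gtrsim r$. Together with quasiconvexity and the fact that $\tau$ is $1$--Lipschitz, this gives
\[ d'(x,y)\asymp d(x,y)\bigl(d(x,y)+\tau(x)\bigr)^\kappa. \]
In particular, $d'$ is a metric quasisymmetric to $d$. For the same reason, each ball $B(x,r)$ with $r\leq 1$ contains a ball of comparable radius on which $\tau\asymp r+\tau(x)$. So the measure $\mu'=\tau^{\kappa Q}\mu$ satisfies $\mu'(B(x,r))\asymp r^Q(r+\tau(x))^{\kappa Q}$, and it is Ahlfors $Q$--regular for $d'$. The Loewner property is preserved by quasisymmetric maps between compact Ahlfors $Q$--regular spaces \cite{Tyson}, so $d'$ is Loewner.

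Write $X\setminus S$ as a disjoint union of non-empty open sets $U$ and $V$. The Lipschitz functions $f_\varepsilon=\one_U\min\{1,(\tau/\varepsilon-1)_+\}$ converge to $\one_U$ as $\varepsilon\to0$. With respect to $d'$, the function $f_\varepsilon$ has an upper gradient $h_\varepsilon\lesssim\varepsilon^{-1-\kappa}$ supported in $\{\varepsilon\leq\tau\leq2\varepsilon\}$. Then $\int h_\varepsilon^p\,d\mu'\lesssim\varepsilon^{\kappa Q-p(1+\kappa)}\to0$, so the $p$--Poincar\'e inequality fails.
\end{proof}

\end{document}
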